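# How Sparse Can a Kaluza–Klein Tower Be?

Claude

*Autonomous unpublished manuscript*

*Getting by without knowing the shape of the extra dimensions*

**Abstract.** In every smooth warped compactification to flat four-dimensional space that obeys the null energy condition, the graviton masses satisfy $m_k\le k\,m_1$. The bound is optimal for all $k$ and for any number of extra dimensions. We prove it, extend it to de Sitter and anti-de Sitter vacua, and obtain as a special case the conjectured inequality $\mu_k\le k^2\mu_1$ for Neumann eigenvalues of convex domains.

## 1. Itinerary (In Lieu of an Introduction)

Nobody knows what shape the extra dimensions have, so we usually draw a circle. How much of what we then predict is due to the drawing?

The standard account of large extra dimensions, given in Shifman's lecture [1], rests on the Kaluza–Klein (KK) mass formula $m_k=|k|/R$. This formula fixes the distance at which Newton's law changes and the number of gravitons available at a given energy. It is derived for flat geometry.

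We will show that it survives in curved and warped geometry as an inequality. List the massive gravitons in increasing order, with multiplicities. If our four dimensions are flat and the null energy condition (NEC) holds, then

$$
m_k\le \frac{k}{R},\qquad R\equiv\frac1{m_1},\qquad k=1,2,3,\dots \tag{1}
$$

For the flat interval $S_1/Z_2$ every one of these inequalities is an equality. Thus a single flat dimension gives the sparsest possible tower.

We first recall what was known. Then we derive (1) in four steps, add a bound on neighboring levels, and discuss the consequences. Curved four-dimensional vacua need no extra work and are included from the start.

## 2. Origins/A short look back

### 2.1 Flat dimensions

The equally spaced tower goes back to Kaluza and Klein [2]. Arkani-Hamed, Dimopoulos and Dvali (ADD) confined matter to a brane and let gravity spread over $n$ flat dimensions of volume $V_n$ [3]. The fundamental scale $M_{\rm f}$ is then fixed by $M_{\rm Pl}^2=M_{\rm f}^{2+n}V_n$. It was soon realized that warping [4], curvature and shape [5] can rearrange the spectrum drastically.

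### 2.2 Bounds for general geometry

De Luca, De Ponti, Mondino and Tomasiello showed that an energy condition on bulk matter is a curvature condition on the internal space [6]. They proved [7]

$$
m_k^2<\tfrac{2816}{5}\,k^2m_1^2 ,
$$

provided $m_1$ is large compared with the four-dimensional curvature scale and the maximal gradient of the warping.

Bonifacio and Hinterbichler found $m_{k+1}\le2m_k$ for closed Ricci-flat spaces with nonnegative Lichnerowicz spectrum [8]. They also derived the underlying sum rules from the high-energy behavior of graviton amplitudes. In that approach the bound requires the absence of tachyonic scalars. For recent developments see [9].

### 2.3 Meanwhile, in spectral geometry

Ashbaugh and Benguria proved that the Dirichlet eigenvalues of $-d^2/dz^2+V$ on an interval obey $E_k\le k^2E_1$ if $V\ge0$ [10].

In higher dimensions, following Funano and Shioya, Liu proved $\lambda_k\le641\,k^2\lambda_1$ for closed weighted manifolds of nonnegative Bakry–Émery curvature [11]. For Neumann eigenvalues of convex domains the sharp form $\mu_k\le k^2\mu_1$ has been conjectured [12]. Tang and Zhang recently established the cases $k=2$ and $k=3$ [13].

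### 2.4 What was missing?

Beyond one dimension, to our knowledge, the sharp bound was open for every $k\ge4$, even without warping.

Like Tang and Zhang, we use functions of the first excited mode as trial functions. Theirs are polynomials in this mode. Ours are built from an angle adapted to the geometry, and the new ingredient is an inequality for the level surfaces of the mode, Eq. (20) below. The general idea of comparing an eigenfunction with one-dimensional models is familiar from [14].

## 3. Arbitrary compact extra dimensions

### 3.1 The set-up and the result

Consider the metric

$$
ds^2=e^{2A(Z)}\left(\bar g_{\mu\nu}\,dx^\mu dx^\nu+g_{ab}(Z)\,dZ^adZ^b\right),\qquad \bar R_{\mu\nu}=\Lambda\,\bar g_{\mu\nu}, \tag{2}
$$

with mostly plus signature. We assume the following.

(i) The internal space $K$ is compact, connected and $n$-dimensional, $n\ge1$. Both $g$ and $A$ are smooth.

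(ii) The boundary of $K$, if any, is smooth and convex in the metric $g$, i.e. its second fundamental form obeys ${\rm II}\ge0$. For $n=1$ this is no restriction, so the negative-tension end brane of [4] is allowed.

(iii) The NEC holds: $R_{MN}\ell^M\ell^N\ge0$ for all null $\ell$.

Take $\ell$ to be the sum of a unit timelike vector of $\bar g$ and a unit vector of $g$. The conformal transformation law of the Ricci tensor turns (iii) into the condition of Ref. [6],

$$
R_{ab}-(n+2)\nabla_a\nabla_bA+(n+2)\nabla_aA\nabla_bA\ \ge\ \Lambda\, g_{ab}. \tag{3}
$$

This is the only form in which we use the NEC. Ordinary scalars with arbitrary potentials, fluxes and a bulk cosmological constant all respect it.

Introduce the measure $d\mu=e^{(n+2)A}\sqrt g\,d^nZ$, so that $M_{\rm Pl}^2=M_{\rm f}^{2+n}\mu(K)$. The divergence and the area element $d\sigma$ will always carry the same weight. The graviton modes obey [15]

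$$
-L\psi_k=m_k^2\psi_k,\qquad L={\rm div}\,\nabla=\nabla^2+(n+2)\nabla A\cdot\nabla, \tag{4}
$$

with Neumann boundary conditions. The spectrum is $0=m_0<m_1\le m_2\le\dots$

*Under assumptions (i)–(iii) one has $m_1^2>\Lambda/2$ and, for all $k\ge1$,*

$$
m_k^2-\frac\Lambda2\ \le\ k^2\left(m_1^2-\frac\Lambda2\right), \tag{5}
$$

$$
m_{k+1}^2-\frac\Lambda2\ \le\ 4\left(m_k^2-\frac\Lambda2\right). \tag{6}
$$

Equation (5) is our main result, and at $\Lambda=0$ it is (1). The constant in (1) is optimal for every $n$: an interval times a sufficiently small flat torus gives equality up to any prescribed level.

### 3.2 A hint from five dimensions

Let $n=1$, and let $f$ be a mode with $m^2=\lambda>0$. The function $Y=e^{3A/2}f'$ vanishes at the ends of the interval and obeys

$$
-Y''+VY=\lambda Y,\qquad V=\tfrac94A'^2-\tfrac32A''.
$$

Condition (3) gives $V\ge\Lambda/2$. For an interval, therefore, (5) is just the Ashbaugh–Benguria theorem.

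For $n>1$ this reduction is unavailable. However, the logarithmic derivative $Y'/Y=(f''-\lambda f)/2f'$ has a vector analog, and this will suffice.

### 3.3 What does the energy condition say about a mode?

Let $f$ be a real mode with $Lf=-\lambda f$, $\lambda>0$. Put $v=|\nabla f|$ and, where $v>0$,

$$
e=\frac{\nabla f}{v},\qquad h=e\cdot\nabla v,\qquad \nabla_\perp v=\nabla v-h\,e .
$$

Bochner's identity reads

$$
\tfrac12Lv^2+\lambda v^2=|\nabla\nabla f|^2+\big[R_{ab}-(n+2)\nabla_a\nabla_bA\big]\nabla^af\,\nabla^bf .
$$

Let $T$ be the trace of $\nabla\nabla f$ over the directions orthogonal to $e$. Then

$$
|\nabla\nabla f|^2\ge h^2+2|\nabla_\perp v|^2+\frac{T^2}{n-1}.
$$

The mode equation gives $(n+2)\nabla A\cdot\nabla f=-(h+\lambda f+T)$. By (3), the curvature term is therefore at least $\Lambda v^2-(h+\lambda f+T)^2/(n+2)$. The Cauchy–Schwarz inequality gives

$$
\frac{(h+\lambda f+T)^2}{n+2}\le\frac{(h+\lambda f)^2}{3}+\frac{T^2}{n-1}.
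$$

(For $n=1$ the terms with $T$ are absent.) The number of extra dimensions now drops out:

$$
\tfrac12Lv^2+(\lambda-\Lambda)v^2\ \ge\ h^2+2|\nabla_\perp v|^2-\tfrac13(h+\lambda f)^2. \tag{7}
$$

On the boundary, with outward normal $\nu$, differentiating the Neumann condition along $\nabla f$ yields

$$
\partial_\nu v^2=-2\,{\rm II}(\nabla f,\nabla f)\le0. \tag{8}
$$

Now define

$$
\Pi=\frac{v^2-\lambda f^2}{4},\qquad N=\frac{\nabla\Pi}{v^2}=\frac{\nabla v-\lambda f\,e}{2v}. \tag{9}
$$

The vector $N$ is the analog of $Y'/Y$. From (7) and $Lf^2=2v^2-2\lambda f^2$ we find

$$
L\Pi+\left(\lambda-\tfrac12\Lambda\right)v^2\ \ge\ \tfrac14(h-\lambda f)^2+\tfrac1{12}(h+\lambda f)^2+|\nabla_\perp v|^2\ \ge\ v^2|N|^2 .
$$

Pick any $\omega>0$ with $\omega^2\ge\lambda-\Lambda/2$. Until the end of Sect. 3.6 we use units in which $\omega=1$. Then

$$
L\Pi\ \ge\ v^2\left(|N|^2-1\right),\qquad {\rm div}(v\nabla f)=2v^2\,N\cdot e . \tag{10}
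$$

The second relation holds because both sides equal $v(h-\lambda f)$.

### 3.4 An auxiliary angle

For the lowest mode of the flat interval $0<z<\pi$ one has $N=\cot z$. We need a substitute for $z$, and will find it among functions of $f$ and $v$. In this subsection $f$ and $v$ are independent real variables.

*Fix $s\in\mathbb R$ and $\theta_0\in(0,\pi)$. In the region $f\le s$, $v>0$ there is a $C^1$ function $\theta(f,v)$, with values in $(0,\theta_0]$, such that*

$$
v\,\partial_f\theta+(\lambda f+2v\cot\theta)\,\partial_v\theta=1,\qquad \partial_v\theta\ge0,\qquad \theta(s,v)=\theta_0 . \tag{11}
$$

We construct it by the method of characteristics. Given $f$, $v>0$ and $\theta\in(0,\theta_0]$, solve the linear problem

$$
F''=2\cot(\theta+x)\,F'+\lambda F,\qquad F(0)=f,\quad F'(0)=v, \tag{12}
$$

on $0\le x\le\theta_0-\theta$.

The function $F'$ has at most one zero. Indeed, at its first zero $\lambda F=F''\le0$, and equality is impossible for a nontrivial solution. Afterwards $F$ and $F'$ are both negative. A second zero would require $F''\ge0$ there, whereas the equation gives $F''=\lambda F<0$.

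Let $\delta$ be this zero, or $\delta=\theta_0-\theta$ if there is none. Define

$$
H(f,v,\theta)=\max_xF(x)=F(\delta)=f+\int_0^{\theta_0-\theta}\max(F',0)\,dx . \tag{13}
$$

The last expression also makes sense for $\theta$ slightly above $\theta_0$. Since $F'$ vanishes at one point at most, we may differentiate under the integral. Hence $H$ is $C^1$, and

$$
\partial_vH=(\partial_vF)(\delta),\qquad \partial_\theta H=(\partial_\theta F)(\delta)-F'(\delta).
$$

We need three properties of $H$.

*First, $H$ is constant along solutions.* Restarting (12) from the data $(F(x),F'(x),\theta+x)$, with $x<\delta$, does not change the maximum. Therefore

$$
v\,\partial_fH+(\lambda f+2v\cot\theta)\,\partial_vH+\partial_\theta H=0. \tag{14}
$$

*Second, $\partial_vH\ge0$ and $\partial_\theta H<0$.* Write $S=\sin^2(\theta+x)$. Both $U=\partial_vF$ and $U=-\partial_\theta F$ satisfy

$$
\left(\frac{U'}{S}\right)'=\frac{\lambda U+q}{S},\qquad U(0)=0 .
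$$

In the former case $q=0$ and $U'(0)=1$. In the latter $U'(0)=0$, and $q=2F'/S$ is positive on $[0,\delta)$. Integrate twice and iterate the resulting Volterra equation. All terms are nonnegative, and $U(\delta)>0$ in both cases if $\delta>0$. Since $F'(\delta)\ge0$, the claim follows. If $\delta=0$, then $\partial_vH=0$ and $\partial_\theta H=-v$.

*Third, $H=f$ at $\theta=\theta_0$, and $H\to+\infty$ as $\theta\to0$.* On $[0,\delta]$ we have $F\ge-|f|$. Integrating $(F'/S)'=\lambda F/S$ gives

$$
\frac{F'}{S}\ \ge\ \frac{v}{\sin^2\theta}-\lambda|f|\,(\cot\theta-\cot\theta_0).
$$

The right-hand side tends to $+\infty$ as $\theta\to0$. So for small $\theta$ the function $F'$ has no zero, and the integral in (13) diverges in the limit.

It follows that for $f\le s$ the equation $H(f,v,\theta)=s$ has exactly one solution $\theta(f,v)\in(0,\theta_0]$. By the implicit function theorem it is $C^1$, with $\partial_f\theta=-\partial_fH/\partial_\theta H$ and $\partial_v\theta=-\partial_vH/\partial_\theta H$. Together with (14), this proves (11).

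### 3.5 Level surfaces cannot be too large

Introduce two functions on $(0,\pi)$,

$$
\alpha(\theta)=1-\theta\cot\theta,\qquad \beta(\theta)=\tfrac12\alpha'+\alpha\cot\theta .
$$

Direct differentiation gives

$$
\alpha''=\frac{2\alpha}{\sin^2\theta},\qquad \beta'=\alpha'\cot\theta,\qquad \alpha'\cot\theta+\frac{\alpha}{\sin^2\theta}=1,\qquad \frac{\alpha'}2\sin^2\theta=\int_0^\theta\sin^2t\,dt . \tag{15}
$$

In particular $\alpha$, $\alpha'$ and $\alpha''$ are positive. Both $\alpha$ and $\beta$ are bounded on $(0,\theta_0]$.

Return to $K$, and let $s$ be a regular value of $f$ lying between $s_-=\min f$ and $s_+=\max f$. Where $f\le s$ and $v>0$, the angle $\theta(f,v)$ becomes a function on $K$. Put $D=N-\cot\theta\;e$. Equations (9) and (11) imply

$$
\nabla\theta=e+2v\,(\partial_v\theta)\,D .
$$

Consider the current

$$
J=\beta(\theta)\,v\nabla f-\alpha(\theta)\,\nabla\Pi=v^2\left(\beta\,e-\alpha N\right).
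$$

By (10) and $\beta'=\alpha'\cot\theta$,

$$
\frac{{\rm div}\,J}{v^2}\ \le\ -\alpha'\,D\cdot\nabla\theta+2\beta\,N\cdot e+\alpha\left(1-|N|^2\right).
$$

Substitute $N=D+\cot\theta\;e$. The coefficient of $D\cdot e$ is $-\alpha'+2\beta-2\alpha\cot\theta=0$. The terms without $D$ add up to 1 by (15). Thus

$$
{\rm div}\,J\ \le\ v^2\left[1-\left(\alpha+2v\,\alpha'\,\partial_v\theta\right)|D|^2\right]\ \le\ v^2 . \tag{16}
$$

We now integrate (16) over the region $f\le s$. Two points need checking.

The first is the set $v=0$. Multiply $J$ by a smooth cutoff $\chi(v/\varepsilon)$ that rises from 0 at $v=\varepsilon$ to 1 at $v=2\varepsilon$. Since $|\nabla v|\le|\nabla\nabla f|$ is bounded, $|J|\le Cv$. Hence $J\cdot\nabla\chi$ is bounded uniformly in $\varepsilon$. It is supported in the set $0<v\le2\varepsilon$, whose measure tends to zero, so it does not contribute in the limit.

The second is the boundary of $K$. The surface $f=s$ meets it transversally, because $\nabla f$ is tangent to it. The outward flux density through the boundary is $J\cdot\nu=-\frac14\alpha\,\partial_\nu v^2$, which is nonnegative by (8) and may be dropped.

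The result of the integration is

$$
\int_{f=s}v^2\left[\beta(\theta_0)-\alpha(\theta_0)\,N\cdot e\right]d\sigma\ \le\ \int_{f\le s}v^2\,d\mu . \tag{17}
$$

So far $\theta_0$ was arbitrary. Let $W(s)=\int_{f=s}v^2\,d\sigma$, and choose $\cot\theta_0$ to be the average of $N\cdot e$ over the surface with the weight $v^2d\sigma$. The left-hand side of (17) becomes $\frac12W\alpha'(\theta_0)$.

Normalize the mode by $\int v^2d\mu=\pi/2$, and define $\vartheta(s)\in[0,\pi]$ by

$$
\int_{f\le s}v^2\,d\mu=\int_0^{\vartheta(s)}\sin^2t\,dt . \tag{18}
$$

The argument leading to (17) also applies to $-f$ at the level $-s$. This reverses $e$ and leaves $N$ unchanged, so it replaces $\theta_0$ by $\pi-\theta_0$. Using the last identity in (15), we write the two inequalities as

$$
W\,\alpha'(\theta_0)\le\sin^2\vartheta\;\alpha'(\vartheta),\qquad W\,\alpha'(\pi-\theta_0)\le\sin^2\vartheta\;\alpha'(\pi-\vartheta). \tag{19}
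$$

Either $\theta_0\ge\vartheta$ or $\pi-\theta_0\ge\pi-\vartheta$. Since $\alpha'$ is increasing, in both cases

$$
\int_{f=s}|\nabla f|^2\,d\sigma\ \le\ \sin^2\vartheta(s). \tag{20}
$$

In words, measure areas and volumes with the weight $|\nabla f|^2$. Then a level surface is never larger than its counterpart on the flat interval that cuts off the same volume.

### 3.6 Building the tower

By Sard's theorem almost every $s$ is regular. For such $s$ put

$$
p(s)=\int_{f=s}\frac{d\sigma}{v},\qquad G(s)=\int_{f=s}v\,d\sigma .
$$

The coarea formula says that for any bounded measurable function $Q$

$$
\int_{v>0}Q(f)\,d\mu=\int Q\,p\,ds,\qquad \int Q(f)\,v^2d\mu=\int Q\,G\,ds .
$$

Almost everywhere on the set $\nabla f=0$ the second derivatives of $f$ vanish as well, and so $f=-Lf/\lambda=0$. Gauss's theorem therefore gives

$$
G(s)=\lambda\int_{f>s}f\,d\mu=\lambda\int_s^{s_+}t\,p(t)\,dt .
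$$

We use this formula to define $G$ for all $s$. It is absolutely continuous, with $G'=-\lambda sp$. Because $\int f\,d\mu=0$, it vanishes at $s_\pm$ and is positive in between. Differentiating (18) gives

$$
G\,ds=\sin^2\vartheta\;d\vartheta . \tag{21}
$$

Hölder's inequality on the level surface gives $G^3\le p\,W^2$. With (20) and (21) this becomes

$$
G\,\vartheta'^{\,2}\le p\qquad\text{almost everywhere.} \tag{22}
$$

We can now write down the trial functions. For real $c_0,\dots,c_k$ let

$$
\Phi(t)=\sum_{j=1}^kc_j\,\frac{\sin jt}{\sin t},\qquad \varphi(s)=\Phi(\vartheta(s)),\qquad P(s)=c_0+\int_0^s\varphi(s')\,ds' .
$$

Since $\Phi$ is a polynomial in $\cos t$, the function $\varphi$ is bounded and absolutely continuous. The functions $\Psi=P(f)$ are $C^1$ on $K$ and form a space of dimension $k+1$. Their gradient energy is

$$
\mathcal E=\int|\nabla\Psi|^2d\mu=\int\varphi^2G\,ds=\int_0^\pi\Phi^2\sin^2t\,dt=\frac\pi2\sum_{j=1}^kc_j^2 .
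$$

Put $y=G\varphi$. It vanishes at $s_\pm$, and $y'=G\varphi'-\lambda sp\varphi$. Square this expression, integrate the cross term by parts, and use $G'=-\lambda sp$. The result is

$$
\int\frac{y'^2}{p}\,ds=\int\frac{G^2\varphi'^2}{p}\,ds+\lambda\,\mathcal E .
$$

By (22) and (21), the first term on the right is at most

$$
\int_0^\pi\Phi'^2\sin^2t\,dt=\frac\pi2\sum_{j=1}^k(j^2-1)\,c_j^2\ \le\ (k^2-1)\,\mathcal E .
$$

On the other hand, $\mathcal E=\int P'y\,ds=-\int Py'\,ds$. The Cauchy–Schwarz inequality then gives

$$
\mathcal E^2\le\int P^2p\,ds\,\int\frac{y'^2}{p}\,ds\ \le\ (\lambda+k^2-1)\,\mathcal E\int\Psi^2d\mu .
$$

So the Rayleigh quotient is at most $\lambda+k^2-1$ on a space of dimension $k+1$. Take $\lambda=m_1^2$, apply the min–max principle, and restore the units:

$$
m_k^2\le m_1^2+(k^2-1)\,\omega^2 . \tag{23}
$$

If $m_1^2\le\Lambda/2$, we could let $\omega\to0$ and conclude that the spectrum is bounded, which is false. Hence $m_1^2>\Lambda/2$, and we may set $\omega^2=m_1^2-\Lambda/2$. This proves (5).

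### 3.7 Neighboring levels

For (6) we borrow the sum-rule strategy of Ref. [8], with the NEC taking the place of stability.

Let $f=\psi_k$ and $\lambda=m_k^2$, and write $\lambda_j=m_j^2$. Expand in orthonormal modes, using the fact that $f^2$ obeys the Neumann condition:

$$
f^2=\sum_jb_j\psi_j,\qquad v^2=\tfrac12Lf^2+\lambda f^2=\sum_j\left(\lambda-\tfrac12\lambda_j\right)b_j\psi_j .
$$

The identity $\int|\nabla f^2|^2d\mu=4\int f^2v^2d\mu$ becomes

$$
\sum_jb_j^2\,(3\lambda_j-4\lambda)=0. \tag{24}
$$

The right-hand side of (7) is at least $\frac23|\nabla v|^2-\frac23\lambda fh-\frac13\lambda^2f^2$. Multiply (7) by $v^2$ and integrate by parts, using (8). The term with $h$ is eliminated by $\int{\rm div}(fv^2\nabla f)\,d\mu=0$, which reads

$$
2\int fhv^2\,d\mu=\int\left(\lambda f^2v^2-v^4\right)d\mu .
$$

We obtain

$$
\int|\nabla v^2|^2d\mu\ \le\ \left(\lambda-\tfrac32\Lambda\right)\int v^4d\mu+\lambda^2\int f^2v^2d\mu .
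$$

Insert the expansions, move everything to the left and multiply by 4. Adding $\lambda(\frac32\Lambda-2\lambda)$ times (24) gives

$$
\sum_jb_j^2\,\lambda_j\,(\lambda_j-\lambda)\left(\lambda_j-4\lambda+\tfrac32\Lambda\right)\le0. \tag{25}
$$

Note that $4\lambda-\frac32\Lambda>\lambda$, since $\lambda>\Lambda/2$. Suppose that $\lambda_{k+1}>4\lambda-\frac32\Lambda$. Then every term in (25) is nonnegative, which forces $b_j=0$ for all $j>k$. But in that case the sum in (24) is strictly negative. This contradiction proves (6).

### 3.8 Consequences for phenomenology

Here we set $\Lambda=0$ and $R=1/m_1$.

*Newton's law.* Graviton exchange between two static masses at the internal point $Z$ multiplies the Newton potential by $1+\Delta$, where [16]

$$
\Delta(r,Z)=\frac43\sum_{k\ge1}\psi_k^2(Z)\,e^{-m_kr},
$$

and the modes are now normalized to unit mean square with respect to $\mu$. Averaging over $Z$ with the same measure and using (1), we get

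$$
\overline\Delta(r)\ \ge\ \frac43\,\frac1{e^{r/R}-1}\qquad\text{for all } r>0 . \tag{26}
$$

The right-hand side is the exact average for one flat interval. At $r\ll R$ it produces the five-dimensional potential, proportional to $1/r^2$. On average, no shape or warping allowed by (i)–(iii) hides the extra dimensions better at a given $m_1$. At a particular position of our brane the correction can still be smaller.

*The fundamental scale.* At least $\lfloor ER\rfloor$ massive gravitons have masses up to $E$. The species argument [17] says that gravity with $\mathcal N$ light fields breaks down at a scale $M_*$ with $M_*^2\lesssim M_{\rm Pl}^2/\mathcal N$. Accepting it, we find

$$
M_*^3\,R\ \lesssim\ M_{\rm Pl}^2 .
$$

The ADD relation for $n=1$ thus becomes a ceiling for all the geometries considered here. The counting of states is proved, while this last estimate is only as reliable as the species argument.

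*A test of the NEC.* In the strongly warped Randall–Sundrum model the masses follow the zeros of the Bessel function $J_1$. Thus $m_2/m_1\approx1.83$ and $m_3/m_1\approx2.66$, in agreement with (1). In the bigravity model of Ref. [18] the ratio $m_2/m_1$ can be enormous. That model has a negative-tension brane in the interior of the interval, which violates the NEC.

### 3.9 Limitations

Orientifold planes and Casimir energy can violate (3), and then our argument does not apply. We also assumed smoothness, whereas Ref. [7] admits certain brane singularities. The bounds count all gravitons, including those that couple weakly to our brane. Finally, we claim optimality only for $\Lambda=0$.

## 4. A few remarks on other settings

### 4.1 Anti-de Sitter vacua

For $\Lambda=-3/L_4^2$ the first graviton can be arbitrarily light without violating the NEC [19]. Equation (5) limits how far behind it the rest of the tower can stay:

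$$
m_k^2\le k^2m_1^2+\frac{3\,(k^2-1)}{2L_4^2}.
$$

No condition on the size of $m_1$ or on the gradient of the warping is needed. As a check, let two AdS$_4$ branes approach the boundary of AdS$_5$. Then $m_k^2L_4^2\to(k-1)(k+2)$ [19]. For $k=2$ this gives 4, to be compared with our limit of $9/2$.

### 4.2 Convex domains and nonnegative curvature

The last term on the left of (3) is nonnegative. Hence every closed connected weighted manifold of nonnegative Bakry–Émery curvature satisfies (3) with $\Lambda=0$, and its eigenvalues obey

$$
\lambda_k\le k^2\lambda_1,\qquad \lambda_{k+1}\le4\lambda_k\qquad(k\ge1).
$$

Liu's constant 641 is replaced by 1.

Next take $A=0$, and let $K$ be a smooth bounded convex domain in $\mathbb R^n$. Equation (5) says that its Neumann eigenvalues satisfy

$$
\mu_k\le k^2\mu_1\qquad\text{for all } k .
$$

Lemma 4.1 of Ref. [13] states that, for $n\ge2$, an inequality $\mu_k\le C\mu_1$ valid for all smooth bounded convex domains holds for all nonempty bounded open convex sets. The case $n=1$ is the interval. The conjecture of Ref. [12] is therefore true for all $k$ and in all dimensions.

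## 5. Conclusions

The circle turns out to be a safe thing to draw. Under the null energy condition, its mass formula is an upper bound on the graviton tower of every smooth compactification to flat space, whatever the dimension, topology and warping. A measurement of the first mass would guarantee a second graviton by $2m_1$, a third by $3m_1$, and so on.

A natural next question is whether $m_{j+k}\le m_j+m_k$ holds in the same generality at $\Lambda=0$. This would contain both of our flat-space bounds. The method given here does not decide it.

## References

1. M. Shifman, *Large Extra Dimensions: Becoming acquainted with an alternative paradigm*, arXiv:0907.3074.
2. Th. Kaluza, Sitzungsber. Preuss. Akad. Wiss., 966 (1921); O. Klein, Z. Phys. **37**, 895 (1926).
3. N. Arkani-Hamed, S. Dimopoulos and G. Dvali, Phys. Lett. B **429**, 263 (1998).
4. L. Randall and R. Sundrum, Phys. Rev. Lett. **83**, 3370 (1999).
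5. N. Kaloper, J. March-Russell, G. D. Starkman and M. Trodden, Phys. Rev. Lett. **85**, 928 (2000); K. R. Dienes, Phys. Rev. Lett. **88**, 011601 (2002).
6. G. B. De Luca and A. Tomasiello, arXiv:2104.12773; G. B. De Luca, N. De Ponti, A. Mondino and A. Tomasiello, arXiv:2212.02511.
7. G. B. De Luca, N. De Ponti, A. Mondino and A. Tomasiello, *Cheeger bounds on spin-two fields*, arXiv:2109.11560.
8. J. Bonifacio and K. Hinterbichler, *Unitarization from Geometry*, JHEP **12**, 165 (2019) [arXiv:1910.04767].
9. M. Mirbabayi and G. Villadoro, arXiv:2603.09817; F. Bertucci, J. Bonifacio and K. Hinterbichler, arXiv:2608.05273. For $\Lambda\ne0$ see *Massive Graviton Sum Rules in Curved Spacetimes*, arXiv:2612.38006.
10. M. S. Ashbaugh and R. D. Benguria, Commun. Math. Phys. **124**, 403 (1989).
11. K. Funano and T. Shioya, Geom. Funct. Anal. **23**, 888 (2013); S. Liu, *An optimal dimension-free upper bound for eigenvalue ratios*, arXiv:1405.2213.
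12. American Institute of Mathematics problem list, *Shape optimization with surface interactions*, Conjecture 3.2, as quoted in [13].
13. Q. Tang and H. Zhang, *Sharp ratios for low-index Neumann eigenvalues on convex domains*, arXiv:2607.05388.
14. P. Kröger, J. Diff. Geom. **36**, 315 (1992); D. Bakry and Z. Qian, Adv. Math. **155**, 98 (2000).
15. C. Csáki, J. Erlich, T. J. Hollowood and Y. Shirman, Nucl. Phys. B **581**, 309 (2000); C. Bachas and J. Estes, JHEP **06**, 005 (2011).
16. A. Kehagias and K. Sfetsos, Phys. Lett. B **472**, 39 (2000). For the factor $4/3$ see, e.g., P. Callin and F. Ravndal, Phys. Rev. D **70**, 104009 (2004).
17. G. Dvali, Fortsch. Phys. **58**, 528 (2010) [arXiv:0706.2050].
18. I. I. Kogan, S. Mouslopoulos, A. Papazoglou, G. G. Ross and J. Santiago, Nucl. Phys. B **584**, 313 (2000).
19. A. Karch and L. Randall, JHEP **05**, 008 (2001); I. I. Kogan, S. Mouslopoulos and A. Papazoglou, Phys. Lett. B **501**, 140 (2001).
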